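# Gaussian confidence radii for kernel mean embeddings and heavy-tailed means in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the mean of a random vector in a Hilbert space, such as a kernel mean embedding, assuming only second moments. A reweighted sample mean, defined by a convex program in the Gram matrix, attains the Gaussian confidence radius $\sqrt{T/n}+\sqrt{2\sigma^2\log(1/\delta)/n}$ with both constants equal to one. Here $T$ and $\sigma^2$ are given bounds on the trace and norm of the second-moment operator, and the result holds for every $n$, $\delta$ and dimension. Under covariance bounds it holds up to a factor $1+o(1)$ that is uniform in the dimension. We also determine the minimax radius in $\mathbb R^d$, including its constant, when $d\ge22\log(1/\delta)$. The main tool is a martingale embedding that cancels the effect of skewness.

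## 1. The problem and previous results

Let $X,X_1,\dots,X_n$ be i.i.d. in a separable real Hilbert space $\mathcal H$, with $\mathbb E\|X\|^2<\infty$. Write
$$\mu=\mathbb EX,\qquad S=\mathbb E[X\otimes X],\qquad \Sigma=S-\mu\otimes\mu,\qquad L=\log(1/\delta).$$
If $X=k(\cdot,Z)$ for a reproducing kernel $k$, then $\mu$ is the kernel mean embedding of the law of $Z$.

Tolstikhin, Sriperumbudur and Muandet [TSM] asked how well this embedding can be estimated. They proved that $n^{-1/2}$ is the minimax rate for translation-invariant kernels. Their lower bound has since been extended to general kernels and spaces [CKS]. The rate does not say how the best error depends on the kernel, the distribution and the confidence level.

The benchmark for that question is the sample mean of Gaussian data. With probability $1-\delta$, its error is at most
$$\sqrt{\frac{\operatorname{tr}\Sigma}{n}}+\sqrt{\frac{2\|\Sigma\|L}{n}}.\tag{1}$$
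Gupta, Hopkins and Price [GHP] ask whether this rate can be matched up to $1+o(1)$ under a covariance bound alone. The following results were known, for $n\gg L$.

* **Up to constants.** Lugosi and Mendelson [LM] attain (1) up to a universal factor. Lerasle, Szabó, Mathieu and Lecué [LSML] do so for kernel mean embeddings.
* **Best uniform constant.** Given bounds on $\operatorname{tr}\Sigma$ and $\|\Sigma\|$, the directional estimates of Catoni and Giulini [CG] and Jung's theorem lose a factor $\sqrt{2d/(d+1)}$ in $\mathbb R^d$, hence $\sqrt2$ in general. For $d\ll L$, [GHP] improve this factor slightly.
* **Constant one in low dimension.** For $d=1$ this is due to Catoni [C], and to Lee and Valiant [LV1] with unknown variance. Rubtsov [R] obtains the radius $(1+o(1))\sqrt{2\|\Sigma\|L/n}$ with unknown covariance for $d=o(L)$. That paper builds on concurrent work of Lee, Mathashery, Valiant and Wang for $d^2\log L=o(L)$.
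* **Constant one in very high dimension.** Lee and Valiant [LV2] obtain it with unknown covariance when $d_{\rm eff}:=\operatorname{tr}\Sigma/\|\Sigma\|\gg L^2$.

These results leave open the range $L\lesssim d_{\rm eff}\lesssim L^2$. They also do not cover infinite-dimensional laws of small effective dimension, which are typical for kernels. The minimax radius when $d/L$ has a positive finite limit is stated as open in [R, Section 7].

## 2. Results

### The estimator

Fix $\lambda>0$ and put
$$x_i=\sqrt{\lambda/n}\,X_i,\qquad h_i=\Big(1+\tfrac32\|x_i\|^2\Big)^{-1/2},\qquad y_i=h_ix_i,\qquad V(w)=\sum_{i=1}^nw_i\,y_i\otimes y_i .$$
Let $w$ minimize
$$\sum_{i=1}^n(w_i-\log w_i)-\log\det\big(I-V(w)\big)\tag{2}$$
over $\{w\in(0,\infty)^n:\|V(w)\|<1\}$, and set
$$\hat\mu_\lambda=\frac1n\sum_{i=1}^nw_ih_iX_i .$$

The objective (2) has a positive definite Hessian. It tends to infinity at the boundary of its convex domain and at infinity. So the minimizer exists and is unique, and by the implicit function theorem it is continuous in the data.

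The determinant in (2) equals that of the $n\times n$ matrix $I_n-(\sqrt{w_iw_j}\langle y_i,y_j\rangle)_{i,j}$. The weights therefore depend only on the Gram matrix.

### The main inequality

**Theorem 1.** Suppose $\lambda\|S\|\le\theta<1$, and let $R=\mathbb E\exp\big(\frac{\lambda n}2\|\hat\mu_\lambda-\mu\|^2\big)$. For every $n\ge1$:

(a) If $\theta\le1/3$, then $R\le\det(I-\lambda S)^{-1/2}$.

(b) In general, $\displaystyle\log R\le\frac{\lambda\operatorname{tr}S}{2(1-\theta)}$.

The bound in (a) is exactly the corresponding exponential moment for the sample mean of Gaussian data with covariance $S$.

### Consequences

**Theorem 2 (the Gaussian rate in every regime).** Let $0<\sigma^2\le T$ and $\delta\in(0,1)$, and put
$$\rho=\sqrt{T/n}+\sqrt{2\sigma^2L/n}.$$

(i) There is an explicit $\lambda=\lambda(T,\sigma,\delta)$ such that $\mathbb P(\|\hat\mu_\lambda-\mu\|>\rho)\le\delta$ for every $n$ and every law with $\operatorname{tr}S\le T$ and $\|S\|\le\sigma^2$.

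(ii) There is an absolute constant $C$ such that, for $n\ge C(1+L)$, some estimator $\hat\mu$ depending on $(T,\sigma,\delta)$ satisfies
$$\|\hat\mu-\mu\|\le\Big(1+C\Big(\frac{1+L}n\Big)^{1/4}\Big)\rho$$
with probability at least $1-\delta$, for every law with $\operatorname{tr}\Sigma\le T$ and $\|\Sigma\|\le\sigma^2$.

Part (ii) answers the question of [GHP] with no condition on the dimension.

For kernel mean embeddings, part (i) requires only $\mathbb Ek(Z,Z)\le T$ and $\mathbb Ef(Z)^2\le\sigma^2\|f\|^2$ for all $f\in\mathcal H$. The kernel may be unbounded. By comparison, the upper bound of [TSM, Proposition A.1] is $\rho$ with both $T$ and $\sigma^2$ replaced by $\sup_zk(z,z)$.

When $d\asymp L$, the bound (1) is not tight even for Gaussian data. Theorem 1(a) gives more. Let $r^*$ be the infimum of all $r$ for which some estimator satisfies $\mathbb P(\|\hat\mu-\mu\|>r)\le\delta$ for every law on $\mathbb R^d$ with $\Sigma\preceq\sigma^2I$. Define $q>0$ by $\mathbb P(\chi_d^2>q^2)=\delta$.

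**Theorem 3 (exact minimax radius).** Always $r^*\ge\sigma q/\sqrt n$. If $L\to\infty$, $L/n\to0$ and $d\ge22L$, then
$$r^*=(1+o(1))\,\frac{\sigma q}{\sqrt n}.$$

In high effective dimension, no information about the covariance is needed.

**Theorem 4 (unknown covariance).** There is an absolute constant $C$ with the following property. Let $\varepsilon,\delta\in(0,1)$, $t=\log(7/\delta)$ and $n\ge C\varepsilon^{-6}t$. Some estimator depending only on $(\varepsilon,\delta)$ satisfies
$$\|\hat\mu-\mu\|\le(1+\varepsilon)\sqrt{\frac{\operatorname{tr}\Sigma}n}+C\varepsilon^{-3/2}\sqrt{\frac{\|\Sigma\|t}n}$$
with probability at least $1-\delta$, for every law with finite second moment.

Theorem 4 weakens the condition $d_{\rm eff}\gg L^2$ of [LV2] to $d_{\rm eff}\gg L$. This is the whole range in which the first term of (1) dominates.

**What remains open.** Suppose $d/L\to\kappa\in(0,22)$, and let $x>1$ solve $\kappa(x-1-\log x)=2$. Theorems 2 and 3 then determine $r^*$ only up to the factor $(1+\sqrt{2/\kappa})/\sqrt x$, whose maximum is numerically about $1.14$. We also do not obtain constant one with unknown covariance when $d_{\rm eff}=O(L)$. There the results of [R] remain the best available.

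### Ideas and credit

We write $R$ as a Gaussian average, over a vector $v$, of the moment generating function of the error. The difficulty is that skewness contributes a cubic term in $v$.

We realize the relevant law of $v$ as the endpoint of a continuous martingale with quadratic variation $\Gamma$. The exponential martingale inequality then controls all powers of $v$ at once. Its cost is a term $\operatorname{tr}(\Gamma V)$, which the barrier in (2) pays for.

The martingale is the Bass martingale [B, BBHK]. Martingale embeddings were used for Gaussian approximation in [EMZ]. Weights given by a fitted quadratic form, analyzed through a Gaussian change of measure, appear in [R], following the PAC-Bayesian method of [CG]. The first term of (2) is the empirical-likelihood penalty.

## 3. Two lemmas

In this section $\mathcal H=\mathbb R^D$ and $\gamma=N(0,I)$. For symmetric matrices $\Gamma\succ0$ and $V\prec I$, define
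$$J(\Gamma)=\tfrac12(\operatorname{tr}\Gamma-D-\log\det\Gamma),\qquad\Phi(V)=-\tfrac12\log\det(I-V).$$
Applying $u-1-\log u\ge0$ to the eigenvalues of $\Gamma^{1/2}(I-V)\Gamma^{1/2}$ gives
$$\tfrac12\operatorname{tr}(\Gamma V)\le J(\Gamma)+\Phi(V),\quad\text{with equality if }\Gamma=(I-V)^{-1}.\tag{3}$$

**Lemma 5 (martingale embedding).** Let $Q$ be a probability measure on $\mathbb R^D$ with mean $a$, such that $\log(dQ/d\gamma)$ is Lipschitz. On some probability space there exist $v\sim Q$ and a random matrix $\Gamma\succ0$ such that
$$\mathbb E\,e^{\langle v,y\rangle-\langle y,\Gamma y\rangle/2}\le e^{\langle a,y\rangle}\quad\text{for all }y\in\mathbb R^D,\tag{4}$$
$$\mathbb EJ(\Gamma)\le \mathrm{KL}(Q\|\gamma)-\tfrac12\|a\|^2.\tag{5}$$

*Proof.* We use the theorems of Brenier and McCann [V, Theorems 2.12 and 4.8]. There is a convex function $\varphi$ such that $\nabla\varphi$ pushes $\gamma$ forward to $Q$. Its Alexandrov Hessian $H$ satisfies
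$$f_\gamma=(f_Q\circ\nabla\varphi)\det H\quad\text{almost everywhere},$$
where $f_\gamma$ and $f_Q$ are the Lebesgue densities. The distributional Hessian of $\varphi$ is a positive semidefinite matrix-valued measure whose absolutely continuous part is $H$.

Let $W$ be a standard Brownian motion with filtration $(\mathcal F_t)$, and put $v=\nabla\varphi(W_1)$. The identity above shows that $\log\det H(W_1)$ is integrable and that
$$\mathrm{KL}(Q\|\gamma)=\tfrac12\mathbb E\|v\|^2-\tfrac D2-\mathbb E\log\det H(W_1).\tag{6}$$

Let $g_s$ be the density of $N(0,sI)$. Since $\nabla\varphi\in L^2(\gamma)$, the function $u_t=\nabla\varphi*g_{1-t}$ is smooth for $0\le t<1$, and $u_t(W_t)=\mathbb E[v\mid\mathcal F_t]$. Itô's formula gives
$$v=a+\int_0^1U_t\,dW_t,\qquad U_t=\nabla u_t(W_t).$$
The matrix $\nabla u_t$ is the convolution of $g_{1-t}$ with the distributional Hessian of $\varphi$. Hence $U_t$ is symmetric and
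$$U_t\succeq\mathbb E[H(W_1)\mid\mathcal F_t]\succ0 .$$

Set $\Gamma=\int_0^1U_t^2\,dt$. Then $\exp(\langle v-a,y\rangle-\langle y,\Gamma y\rangle/2)$ is the terminal value of a nonnegative local martingale started at $1$. This proves (4).

By Itô's isometry, $\mathbb E\operatorname{tr}\Gamma=\mathbb E\|v\|^2-\|a\|^2$. Since $\log\det$ is increasing and concave, two applications of Jensen's inequality give
$$\tfrac12\mathbb E\log\det\Gamma\ge\int_0^1\mathbb E\log\det U_t\,dt\ge\mathbb E\log\det H(W_1).$$
Comparing with (6) proves (5). ∎

Let $\nu$ be $n$ times the law of $x_1$. Inside integrals against $\nu(dx)$, we write
$$s=\|x\|^2,\qquad h=(1+\tfrac32s)^{-1/2},\qquad y=hx,\qquad p=\|y\|^2=h^2s .$$
These satisfy
$$1-h^2=\tfrac32p,\qquad s-p=\tfrac32sp.\tag{7}$$
Put
$$M=\int xx^{\top}d\nu=\lambda S,\qquad M_0=\int yy^\top d\nu\preceq M,$$
and assume $M\prec I$. The rescaled error and its log moment generating function are
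$$\mathcal E=\sqrt{\lambda n}\,(\hat\mu_\lambda-\mu)=\sum_iw_iy_i-\int x\,d\nu,\qquad F(v)=\log\mathbb E\,e^{\langle v,\mathcal E\rangle}.$$

**Lemma 6 (one direction).** For all deterministic $v\in\mathbb R^D$ and $\Gamma,N\succ0$,
$$F(v)\le\int\Big(e^{\langle v,y\rangle-\langle y,(\Gamma+N)y\rangle/2}-1-\langle v,x\rangle\Big)d\nu+J(\Gamma)+J(N)+2\Phi(M_0).$$

*Proof.* **Step 1: a scalar inequality.** Let $\zeta$ and $\xi$ be standard exponential variables. For $Y\in\mathbb R$ and $u\ge0$, Jensen's inequality gives
$$e^Y+u=\mathbb E\exp\big(Y\mathbf 1_{\zeta>u}+\min(\zeta,u)\big)\ge\exp\big(Ye^{-u}+1-e^{-u}\big).$$
Take logarithms, put $u=b\xi$ with $b\ge0$, and use $\mathbb Ee^{-b\xi}=1/(1+b)$. This yields
$$\frac{Y+b}{1+b}\le\mathbb E\log(e^Y+b\xi).\tag{8}$$

**Step 2: optimality of the weights.** Let $V=V(w)$, $B=(I-V)^{-1}$ and $b_i=\langle y_i,By_i\rangle$. The first-order conditions for (2) are $w_i=1/(1+b_i)$.

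Put $Y_i=\langle v,y_i\rangle-\frac12\langle y_i,(\Gamma+N)y_i\rangle$. Applying (3) to both $\Gamma$ and $N$ gives
$$\sum_iw_i\langle v,y_i\rangle=\sum_iw_iY_i+\tfrac12\operatorname{tr}\big((\Gamma+N)V\big)\le\sum_iw_iY_i+\log\det B+J(\Gamma)+J(N).\tag{9}$$

**Step 3: change of measure.** Let $\pi_B$ be the centered, circularly symmetric Gaussian law on $\mathbb C^D$ with covariance $B$. Since $B-I=BV$,
$$\mathrm{KL}(\pi_B\|\pi_I)=\operatorname{tr}(B-I)-\log\det B=\sum_iw_ib_i-\log\det B .$$
For $z\sim\pi_B$, the variable $|z^*y_i|^2$ has the law of $b_i\xi$. By (8) and the Gibbs variational inequality, for every sample,
$$\begin{aligned}\sum_iw_iY_i+\log\det B&=\sum_i\frac{Y_i+b_i}{1+b_i}-\mathrm{KL}(\pi_B\|\pi_I)\\&\le\int\sum_i\log\big(e^{Y_i}+|z^*y_i|^2\big)\,\pi_B(dz)-\mathrm{KL}(\pi_B\|\pi_I)\\&\le\log\int\prod_i\big(e^{Y_i}+|z^*y_i|^2\big)\,\pi_I(dz).\end{aligned}\tag{10}$$

**Step 4: expectation.** For fixed $z$, the factors in the last product are i.i.d. Using $1+u\le e^u$, the expectation of the product is at most
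$$\exp\Big(\int\big(e^{\langle v,y\rangle-\langle y,(\Gamma+N)y\rangle/2}-1\big)d\nu+z^*M_0z\Big).$$
Also $\int e^{z^*M_0z}\pi_I(dz)=\det(I-M_0)^{-1}=e^{2\Phi(M_0)}$. Combining these facts with (9) and (10) proves the lemma. ∎

## 4. Proof of Theorem 1

### Reduction to finite dimension

Project the data onto the first $D$ vectors of an orthonormal basis. By the min-max principle, this does not increase any eigenvalue of $S$. The estimator is continuous in the data, so the error for the projected data converges almost surely to the original error as $D\to\infty$. By Fatou's lemma it suffices to treat $\mathcal H=\mathbb R^D$.

### A bound common to both parts

Let $\theta\in(0,1)$ satisfy $M\preceq\theta I$. Since $w_i\le1$ and $\|y_i\|\le1$, the error $\mathcal E$ is bounded and $F$ is Lipschitz. Moreover,
$$R=\mathbb Ee^{\|\mathcal E\|^2/2}=\int e^{F}d\gamma .$$
Define a probability measure by $dQ=R^{-1}e^Fd\gamma$, and take $a,v,\Gamma$ from Lemma 5. Then
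$$\log R=\mathbb EF(v)-\mathrm{KL}(Q\|\gamma).$$

Fix a deterministic $N\succ0$. For each realization of $(v,\Gamma)$, apply Lemma 6 with $\Gamma+aa^\top/3$ in place of $\Gamma$. Monotonicity of the determinant gives
$$J(\Gamma+aa^\top/3)\le J(\Gamma)+\|a\|^2/6 .$$
Write $\alpha=\langle a,x\rangle$ and $A=e^{-\langle y,Ny\rangle/2}$. Taking expectations and using (4) and (5), we obtain
$$\log R\le\int\big(Ae^{h\alpha-h^2\alpha^2/6}-1-\alpha\big)d\nu-\tfrac13\|a\|^2+J(N)+2\Phi(M_0).\tag{11}$$

We now use Delyon's inequality [D]:
$$e^{u-u^2/6}\le1+u+u^2/3\qquad(u\in\mathbb R).$$
It holds because $\log(1+u+u^2/3)-u+u^2/6$ vanishes at $0$ and has derivative $u^3/(9+9u+3u^2)$.

We also have $\int\alpha^2d\nu=\langle a,Ma\rangle\le\theta\|a\|^2$. So the first two terms of (11) are together at most the integral of
$$A-1-(1-Ah)\alpha-\tfrac13(\theta^{-1}-Ah^2)\alpha^2 .$$
Maximizing this quadratic over $\alpha$ gives
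$$\log R\le J(N)+2\Phi(M_0)+\int\left(A-1+\frac{3(1-Ah)^2}{4(\theta^{-1}-Ah^2)}\right)d\nu.\tag{12}$$
It remains to choose $N$.

### Part (a)

Take $\theta=1/3$ and $N=(I-M_0)^{-1}$. By (3),
$$J(N)+\Phi(M_0)=\tfrac12\operatorname{tr}(NM_0),\qquad J(N)+\Phi(M)\ge\tfrac12\operatorname{tr}(NM).$$
Therefore
$$J(N)+2\Phi(M_0)\le\Phi(M)+\tfrac12\operatorname{tr}(NM_0)-\tfrac12\operatorname{tr}\big(N(M-M_0)\big).$$

The point $x=0$ contributes nothing to any of the integrals. For $x\neq0$, let $r=\langle x,Nx\rangle/s\in[1,\frac32]$, so that $A=e^{-rp/2}$. By (7), (12) and $3-Ah^2\ge2$,
$$\log R\le\Phi(M)+\int\Big(A-1+\frac{rp}2+\frac38(1-Ah)^2-\frac34rsp\Big)d\nu .$$

We have $A-1+rp/2\le r^2p^2/8\le r^2sp/8$. Also
$$0\le1-Ah\le(1-h)+(1-A)\le\frac{3p}{2(1+h)}+\frac{rp}2\le\frac ph\Big(\frac34+\frac r2\Big).$$
Since $(p/h)^2=sp$, the integrand is at most
$$sp\left(\frac{r^2}8+\frac38\Big(\frac34+\frac r2\Big)^2-\frac{3r}4\right)=\frac{sp}{128}(2r-3)(14r-9)\le0 .$$
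Hence $\log R\le\Phi(M)$, which is (a).

### Part (b)

For $\theta\le1/3$, part (b) follows from (a) and $-\log(1-u)\le u/(1-u)$.

Let $\theta>1/3$ and take $N=I$. Then $J(N)=0$ and $A=e^{-p/2}$. Put $\ell=-\theta^{-1}\log(1-\theta)$. Convexity of $-\log(1-u)$ on $[0,\theta]$ gives
$$2\Phi(M_0)\le\ell\operatorname{tr}M_0=\ell\int p\,d\nu .$$

Since $A^2\ge1-p\ge h^2$, we have $1-Ah\le1-h^2=\frac32p$. We also have
$$\theta^{-1}-Ah^2\ge\tfrac{1-\theta}\theta+\tfrac32p,\qquad A-1\le-\tfrac p2+\tfrac{p^2}8,\qquad s\ge p+\tfrac32p^2 .$$
Recall that $\lambda\operatorname{tr}S=\int s\,d\nu$. By (12), it therefore suffices to prove
$$\Big(\ell-\frac12\Big)p+\frac{p^2}8+\frac{27p^2}{16\big(\frac{1-\theta}\theta+\frac32p\big)}\le\frac{p+\frac32p^2}{2(1-\theta)}.\tag{13}$$

For the coefficients of $p$, the assumption $\theta>1/3$ gives
$$\frac1{2(1-\theta)}+\frac12-\ell=\sum_{j\ge2}\Big(\frac12-\frac1{j+1}\Big)\theta^j\ge\frac{\theta^2}6+\frac{\theta^3}4\ge\frac{\theta^2}4 .$$
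For the coefficients of $p^2$, we have $\frac3{4(1-\theta)}-\frac18\ge\frac5{8(1-\theta)}$. So (13) follows from
$$\Big(\frac{\theta^2}4+\frac{5p}{8(1-\theta)}\Big)\Big(\frac32p+\frac{1-\theta}\theta\Big)\ge\frac{27}{16}\,p.\tag{14}$$

By Cauchy–Schwarz, the left side of (14) is at least $p(c_1+c_2)^2$, where $c_1=\theta\sqrt{3/8}$ and $c_2=\sqrt{5/(8\theta)}$. The arithmetic-geometric mean inequality for $c_1,c_2/2,c_2/2$ gives
$$(c_1+c_2)^3\ge\frac{27}4c_1c_2^2=\frac{135}{32}\sqrt{\frac38}>\frac52>\Big(\frac{27}{16}\Big)^{3/2}.$$
This proves (14) and completes the proof of Theorem 1. ∎

## 5. Proofs of the consequences

By Markov's inequality, with probability at least $1-e^{-L}$,
$$n\|\hat\mu_\lambda-\mu\|^2\le\frac{2(L+\log R)}\lambda.\tag{15}$$

To center the data we use the known constant-factor result.

**Pilot estimator** ([LM]; for Hilbert spaces, [LSML, Theorem 1] with the linear kernel). There is an absolute constant $c_0$ such that, for $t\ge1$ and $m\ge c_0t$, some estimator based on $m$ observations and depending only on $t$ has squared error at most
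$$c_0\,\frac{\operatorname{tr}\Sigma+t\|\Sigma\|}{m}$$
with probability at least $1-e^{-t}$.

Below, $C$ and the constants implied by $O(\cdot)$ are absolute.

### Proof of Theorem 2

(i) Let
$$\theta=\frac{\sqrt{2\sigma^2L}}{\sqrt T+\sqrt{2\sigma^2L}},\qquad\lambda=\frac\theta{\sigma^2}.$$
By Theorem 1(b), the right side of (15) is at most
$$\frac{2\sigma^2L}\theta+\frac T{1-\theta}=\big(\sqrt T+\sqrt{2\sigma^2L}\big)^2=n\rho^2 .$$

(ii) Put $\eta=((1+L)/n)^{1/4}$, which we may assume is below a small absolute constant. Set
$$m=\lceil\eta n\rceil,\qquad t=L+1/\eta,\qquad L'=L+\eta^2 .$$
Then $t/m\le\eta^2$, $(1+L)/m\le\eta^3$ and $e^{-t}+e^{-L'}\le\delta$.

Compute a pilot $\mu_0$ from the first $m$ observations. With probability at least $1-e^{-t}$,
$$\|\mu_0-\mu\|^2\le\beta^2:=c_0(T+\sigma^2t)/m .$$
Condition on such a $\mu_0$. The second-moment operator of $X-\mu_0$ has trace at most $T+\beta^2$ and norm at most $\sigma^2+\beta^2$.

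Apply (i) to the remaining vectors $X_i-\mu_0$ with failure probability $e^{-L'}$, and add $\mu_0$ to the result. This gives
$$\sqrt{n-m}\,\|\hat\mu-\mu\|\le\sqrt{T+\beta^2}+\sqrt{2(\sigma^2+\beta^2)L'}\le\sqrt n\,\rho+\sqrt2\,\sigma\eta+\beta\big(1+\sqrt{2L'}\big).$$
Since $\sigma^2\le T$, we have $\sigma\le\sqrt n\,\rho$ and
$$\beta^2(1+L)\le c_0\big(\eta^3T+\eta^2\sigma^2(1+L)\big)=O(\eta^2n\rho^2).$$
Hence $\|\hat\mu-\mu\|\le(1+O(\eta))\rho$. ∎

### Proof of Theorem 3

**Lower bound.** This part is classical. Take data with law $N(\mu,\sigma^2I)$ and the prior $\mu\sim N(0,\tau^2I)$. The posterior is Gaussian with covariance $(n/\sigma^2+\tau^{-2})^{-1}I$. Among balls of a given radius, the one centered at the posterior mean has the largest posterior mass. Letting $\tau\to\infty$ gives $r^*\ge\sigma q/\sqrt n$.

**Upper bound.** By passing to subsequences, assume $d/L\to\kappa\in[22,\infty]$.

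If $\kappa=\infty$, then $q\ge(1-o(1))\sqrt d$ by the law of large numbers. Theorem 2(ii) with $T=\sigma^2d$ gives the claim.

If $\kappa<\infty$, let $x>1$ solve $\kappa(x-1-\log x)=2$. Cramér's theorem for $\chi^2$ variables, whose rate function is $(x-1-\log x)/2$, gives $q^2\sim dx$. Since $22(\frac12-\log\frac32)>2$, we have $x<\frac32$. Hence $1-1/x<\frac13$.

Center the data as in the proof of Theorem 2(ii), with $T=\sigma^2d$. Because $d=O(L)$, we have $\beta^2=o(\sigma^2)$. Choose
$$\lambda=\frac{1-1/x}{\sigma^2+\beta^2}.$$
Theorem 1(a) gives $2\log R\le d\log x$. Also $2L'\sim d(x-1-\log x)$. By (15), with probability at least $1-\delta$,
$$(n-m)\|\hat\mu-\mu\|^2\le(\sigma^2+\beta^2)\frac{2L'+d\log x}{1-1/x}=(1+o(1))\,\sigma^2dx .$$
Since $m=o(n)$, the theorem follows. ∎

### Proof of Theorem 4

It suffices to take $\varepsilon\le1/8$ and prove the bound with leading factor $1+O(\varepsilon)$, since we may then rescale $\varepsilon$.

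Here write $T=\operatorname{tr}\Sigma$ and $\sigma^2=\|\Sigma\|$. The estimator uses neither. Set aside four blocks of $m=\lfloor\varepsilon n\rfloor$ observations, and let $j=\lceil16t\rceil$. Each step is analyzed conditionally on the previous ones.

**Step 1: centering.** Compute a pilot $\mu_0$ from block 1. Let
$$b=\|\mu_0-\mu\|,\qquad Z=X-\mu_0,\qquad\sigma_1^2=\sigma^2+b^2 .$$
Except with probability $e^{-t}$, we have $b^2\le c_0(T+\sigma^2t)/m$.

**Step 2: clipping.** Let $\tau$ be the $j$-th largest value of $\|Z_i\|$ in block 2. Apply binomial Chernoff bounds at the upper $2j/m$ and $j/(2m)$ quantiles of $\|Z\|$. Except with probability $e^{-j/4}+e^{-j/6}\le2e^{-t}$,
$$\mathbb P(\|Z\|>\tau)\le\frac{2j}m,\qquad\mathbb P(\|Z\|\ge\tau)\ge\frac j{2m}.$$
Let $Z'$ be the projection of $Z$ onto the ball of radius $\tau$ about the origin. Put $\mu'=\mathbb EZ'$ and $T'=\mathbb E\|Z'\|^2$. Then
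$$\|\mathbb E[Z'\otimes Z']\|\le\sigma_1^2,\qquad\frac{8t\tau^2}m\le T'\le T+b^2 .$$
By Cauchy–Schwarz, the clipping bias satisfies
$$\|\mathbb EZ-\mu'\|\le\sup_{\|u\|=1}\mathbb E\big[|\langle u,Z\rangle|\mathbf 1_{\|Z\|>\tau}\big]\le\sigma_1\sqrt{2j/m}.\tag{16}$$

**Step 3: scale.** Let $\hat T$ be the average of $\|Z_i'\|^2$ over block 3. The summands lie in $[0,\tau^2]$, and $mT'\ge8t\tau^2$. Chernoff bounds give $T'/2\le\hat T\le2T'$, except with probability $2e^{-t}$.

**Step 4: a second pilot.** Compute a pilot $\mu_1$ for $\mu'$ from the $Z_i'$ in block 4. Except with probability $e^{-t}$,
$$\|\mu_1-\mu'\|^2\le c_0(2\hat T+\sigma_1^2t)/m .$$
Let $\mathcal B$ be the closed ball with center $\mu_1$ and squared radius $3c_0\hat T/m$.

**Step 5: estimation.** Apply $\hat\mu_\lambda$ with $\lambda=t/(\varepsilon\hat T)$ to the remaining $n-4m$ vectors $Z_i'$. Let $\mu_2$ be the projection of the result onto $\mathcal B$, or $\mu_2=\mu_1$ if $\hat T=0$. Output $\hat\mu=\mu_0+\mu_2$.

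**Analysis.** Suppose first that $\sigma_1^2t<\varepsilon^2\hat T$. Then $\lambda\sigma_1^2<\varepsilon$. Also $\mu'\in\mathcal B$, so the projection does not increase the error. By Theorem 1(b) and (15), except with probability $e^{-t}$,
$$(n-4m)\|\mu_2-\mu'\|^2\le\frac{T'}{1-\varepsilon}+2\varepsilon\hat T\le(1+6\varepsilon)T' .$$

Suppose instead that $\sigma_1^2t\ge\varepsilon^2\hat T$. Since $\mu_2\in\mathcal B$, Step 4 gives
$$\|\mu_2-\mu'\|\le C\varepsilon^{-1}\sigma_1\sqrt{t/m}.$$

In both cases we add the bias (16). With probability at least $1-7e^{-t}=1-\delta$,
$$\|\hat\mu-\mu\|\le(1+C\varepsilon)\sqrt{\frac Tn}+C\varepsilon^{-3/2}(\sigma+b)\sqrt{\frac tn}.$$
Finally, Step 1 and $t/n\le\varepsilon^6$ give
$$\varepsilon^{-3/2}\,b\sqrt{\frac tn}\le C\varepsilon\sqrt{\frac{T+\sigma^2t}n}.$$
This term is absorbed into the other two, which proves the theorem. ∎
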